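\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\begin{document}
\title{Stable fractal solutions of the three-marginal optimal transportation problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a dichotomy for optimal transportation with three marginals on the line and a generic $C^3$ cost. Either all optimal plans lie on monotone curves, or there is an open set of smooth marginals whose optimal plan is unique, is induced by a map, and is supported on a purely unrectifiable Sierpi\'nski gasket. These fractal solutions survive all small perturbations of the cost and the marginals. They also occur for three electrons with the Coulomb cost.
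\end{abstract}

\section{Introduction}

Let $\mu_1,\dots,\mu_m$ be probability measures on $n$-dimensional manifolds. A \emph{plan} is a measure $\gamma$ on the product with these marginals, and the multi-marginal optimal transportation problem is to find a plan minimizing
\[
\int c(x_1,\dots,x_m)\,d\gamma .
\]
A basic problem of the subject is to describe the support of an optimal plan.

For two marginals and a cost with invertible mixed Hessian, the support lies locally in an $n$-dimensional Lipschitz submanifold \cite{MPW}. For more marginals, there are classes of costs whose solutions are unique and induced by maps \cite{GS,C,KP}. For a general cost, Pass \cite{P1} placed the support in a Lipschitz submanifold whose dimension is read from the signature of a matrix of mixed second derivatives. This dimension can exceed $n$, and higher dimensional solutions do occur \cite{P1,CN,GZ}. (Dimension is also the subject of the recent preprint \cite{BF}, which we have not been able to consult in full.) These examples rest on symmetries or algebraic identities. They leave open what a solution looks like for \emph{typical} smooth data when the signature is unfavourable.

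The question already arises for three marginals on the line. There the signature is determined by the sign of
\[
J=c_{12}\,c_{13}\,c_{23},
\]
where subscripts denote partial derivatives. If $J<0$, optimal plans lie on monotone curves \cite{C,P1}. If $J>0$, Pass's theorem confines them only to a surface. It is natural to guess that two-dimensional solutions are a degeneracy, and that for generic smooth data the support is a union of curves.

We show that the second half of this guess is false, and we describe the solution that occurs instead. The relevant quantity is a third order invariant $\kappa$ of the cost. Suppose that $J>0$ and $\kappa\neq0$ at a point, and place smooth positive densities on three short intervals near that point, with lengths roughly in a proportion determined by the cost. Then the optimal plan is unique and is induced by a map. Its support is a Cantor set of dimension one, a deformed Sierpi\'nski gasket, which meets every Lipschitz curve in a set of zero mass. The Kantorovich potentials have a dense set of corners. All of this holds on an open set of costs and marginals. Thus, for a generic cost, Pass's signature condition is necessary as well as sufficient for all optimal plans with smooth marginals to be rectifiable. A concrete instance is
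\[
c=(x_1+x_2+x_3)^2+\varepsilon x_1^2x_2
\]
with uniform marginals on $[-1,1]$ and any small $\varepsilon\neq0$.

Fractals have appeared in this subject before. Di Marino, Gerolin and Nenna \cite{DGN} used digit expansions to construct optimal maps for uniform marginals and convex functions of $x_1+\dots+x_m$; our model set $E_0$ is the support of their plan. For those costs, however, every plan carried by a certain hyperplane is optimal, including piecewise linear ones. Seidl et al.\ \cite{S} used the same maps as trial states for the Coulomb cost. Gladkov, Kolesnikov and Zimin \cite{GKZ} showed that the Sierpi\'nski tetrahedron solves a different problem, with cost $xyz$ and uniform two-dimensional projections, and found a dual solution. Their argument uses the exact symmetries of the data. To our knowledge, no fractal solution has previously been shown to be stable.

Our proof is a renormalization argument. On a cube of side $r$, the quadratic part of the cost pushes the plan to within $O(r^2)$ of a plane but is indifferent to its position in that plane. The cubic part decides the position, and on the plane there is only one cubic, up to scale and functions of one variable. We solve this cubic model exactly. We then minimize the true cost among deformed gaskets, and show by comparison with the model at every scale that the minimizer is optimal among all plans.

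The stability theorem concerns three one-dimensional marginals. It has consequences in higher dimensions, notably for the Coulomb cost of density functional theory. Optimal maps for that cost need not exist \cite{O}; we exhibit radial densities for which the radii of the electrons do determine one another, but only through fractal maps. We do not prove stability under arbitrary perturbations when $n\geq2$ or $m\geq4$.

Section 2 states the main theorem. Section 3 solves the model problem and Section 4 proves the theorem. Section 5 gives examples, Section 6 shows that $\kappa$ also governs the existence of diffuse solutions, and Section 7 treats the Coulomb cost.

\section{Structure of the support}

Indices are read modulo $3$, and $\one=(1,1,1)$. Let $c$ be $C^3$. Where $J>0$, put
\[
n_i=\frac{\sqrt J}{c_{i+1,i+2}},\qquad h_i=c_{ii}-n_i^2,\qquad \theta=\sum_i n_i\,dx_i .
\]
Then $c_{ij}=n_in_j$ for $i\neq j$, so that
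\begin{equation}\label{hess}
D^2c=n\otimes n+\operatorname{diag}(h_i),\qquad dc_i=n_i\theta+h_i\,dx_i .
\end{equation}
Define $\kappa$ by $\theta\wedge d\theta=\kappa\,dx_1\wedge dx_2\wedge dx_3$. Explicitly,
\begin{equation}\label{kappa}
\kappa=\sum_{\rm cyclic}\Big(\frac{c_{12}\,c_{133}}{c_{13}}-\frac{c_{13}\,c_{122}}{c_{12}}\Big).
\end{equation}
Up to sign, $\theta$ is unchanged if we reparametrize the three variables separately or add functions of one variable to $c$. The conditions $J>0$ and $\kappa\neq0$ are therefore intrinsic. The second says that $\theta$ is a contact form.

We next describe the plans that will appear. Let $Q=[-1,1]^3$ and
\[
d^1=(0,1,-1),\qquad d^2=(-1,0,1),\qquad d^3=(1,-1,0).
\]
Let $\mathcal U$ be the closed disc of probability vectors within distance $1/100$ of $\bar p=\frac13\one$. For $p\in\mathcal U$ and $a=1,2,3$, set
\[
f^p_a(t)=m^a(p)+p_at,\qquad m^a(p)=(1-p_a)d^a+(p_{a+1}-p_{a-1})\mathbf e_a ,
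\]
where $\mathbf e_a$ is the standard basis. On the $i$th axis, the cubes $f^p_{i+1}(Q)$, $f^p_i(Q)$, $f^p_{i-1}(Q)$ project onto three consecutive intervals which subdivide $[-1,1]$. Any two of the cubes are separated on one axis by the projection of the third.

Choose $p^w\in\mathcal U$ for each finite word $w$ in the letters $1,2,3$. Starting from a map $F_\emptyset(t)=z_\emptyset+r_\emptyset t$ with $r_\emptyset>0$, define
\[
F_{wa}=F_w\circ f_a^{p^w},\qquad Q_w=F_w(Q),\qquad E=\bigcap_{j\ge0}\ \bigcup_{|w|=j}Q_w ,
\]
and write $F_w(t)=z_w+r_wt$. We call $E$ a \emph{gasket} and the cubes $Q_{wa}$ the \emph{children} of $Q_w$. The nested cubes give a homeomorphism from $\Sigma=\{1,2,3\}^{\mathbb N}$ onto $E$. The measure on $E$ which gives $Q_w$ mass $r_w/r_\emptyset$ has uniform marginals on the sides of $Q_\emptyset$.

The subdivision points on an axis will be called \emph{cuts}. They form a countable dense set. A point $s$ of the $i$th side which is not a cut is the $i$th coordinate of exactly one point $X^i(s)\in E$, and $X^i$ is continuous at $s$. A cut is the coordinate of exactly two points of $E$, the one-sided limits of $X^i$.

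\begin{definition}
Let $\mu_i$ have positive continuous densities on compact intervals $I_i$. Identify each $I_i$ with $[-1,1]$ by an increasing or decreasing map that makes $\mu_i$ uniform. A \emph{gasket plan} is a plan which, after such an identification, is one of the measures just constructed.
\end{definition}

\begin{lemma}\label{gasket}
Let $\gamma$ be a gasket plan with support $E$.
\begin{enumerate}
\item $\gamma$ is the only plan carried by $E$, and it is induced by maps $x_2=T_2(x_1)$, $x_3=T_3(x_1)$.
\item $0<\mathcal H^1(E)<\infty$, and $E$ meets every Lipschitz curve in a set that is null for $\mathcal H^1$ and for $\gamma$.
\item Neither $T_2$ nor $T_3$ is Lipschitz on any set of positive measure.
\end{enumerate}
\end{lemma}

\begin{proof}
The identifications are bi-Lipschitz, so we may work in $Q$. The first claim holds because the cuts are countable.

We have $\one\cdot f^p_a(t)=p_{a+1}-p_{a-1}+p_a\one\cdot t$. Summing a geometric series gives
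\begin{equation}\label{flat0}
|\one\cdot t|\le 1/40\qquad\text{on every gasket in }Q,
\end{equation}
and in particular on each $F_w^{-1}(E\cap Q_w)$.

A ball of radius $r\leq1$ centred on $E$ has $\gamma$-measure comparable to $r$. The upper bound comes from the marginals, and the lower bound from a cube of comparable size inside the ball. Hence $\gamma$ is comparable to $\mathcal H^1|_E$. By \eqref{flat0}, the point of $E$ with code $waaa\dots$ is within $r_w/40$ of $F_w(d^a)$. The $d^a$ form an equilateral triangle of side $\sqrt6$, so for any line there is $y\in E\cap Q_w$ at distance at least $r_w/2$ from it. The ball $B(y,r_w/4)$ has mass comparable to $r_w$. Thus $E$ has no approximate tangent line at any point, and is purely unrectifiable \cite[Chapter 15]{M}.

Finally, if $x,x'\in E$ lie in different children of $Q_w$, then $|x-x'|\geq r_w/2$ and $|\one\cdot(x-x')|\le r_w/20$. On $E$, each coordinate is therefore a Lipschitz function of the other two. The third claim now follows from the second.
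\end{proof}

Here is the main result.

\begin{theorem}\label{main}
Let $c^0$ be $C^3$ near $b\in\R^3$, with $J(b)>0$ and $\kappa(b)\neq0$. Let $\rho^0_i$ be positive $C^2$ functions near $b_i$, normalized so that
\begin{equation}\label{balance}
\rho_1^0\,|c^0_{23}|=\rho_2^0\,|c^0_{13}|=\rho_3^0\,|c^0_{12}|\qquad\text{at }b .
\end{equation}
There is $\delta>0$ with the following property. Put $B_i=[b_i-\delta,b_i+\delta]$ and suppose that
\[
\|c-c^0\|_{C^3(B_1\times B_2\times B_3)}\le\delta,\qquad \|\rho_i-\rho_i^0\|_{C^2(B_i)}\le\delta .
\]
Let $I_i\subset B_i$ be compact intervals for which the three numbers $\int_{I_i}\rho_i$ are equal and positive, and let $\mu_i$ be the probability measure on $I_i$ with density proportional to $\rho_i$.

Then the optimal plan for $c,\mu_1,\mu_2,\mu_3$ is unique and is a gasket plan. There are Lipschitz potentials $u_i$ with $\sum_i u_i(x_i)\le c(x)$ on $I_1\times I_2\times I_3$ and equality exactly on its support. The derivative of each $u_i$ jumps at every cut.
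\end{theorem}

We make two remarks before the proof. First, \eqref{balance} does not restrict the shape of the densities, since it can be arranged by multiplying them by constants. Its effect is that the lengths of the $I_i$ are nearly proportional to $|c_{23}|,|c_{13}|,|c_{12}|$. Second, the hypotheses allow arbitrary small changes of the cost in $C^3$, of the densities in $C^2$, and of the six endpoints, because equality of the masses can be restored by multiplying the $\rho_i$ by constants close to $1$. This is the sense in which we speak of an open set of marginals.

\begin{corollary}
Let $K\subset\R^3$ be a compact box. Every cost in an open dense subset of $C^3(K)$ satisfies one of the following alternatives.
\begin{enumerate}
\item For all marginals, every optimal plan lies on a curve which is monotone in each coordinate.
\item For a nonempty open set of marginals with positive $C^2$ densities on intervals, the unique optimal plan is a gasket plan.
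\end{enumerate}
\end{corollary}

\begin{proof}
If $J<0$ on $K$, reflecting coordinates makes all mixed second derivatives negative, and the first alternative holds by \cite{C} and \cite[Section 6]{P1}. If $J>0$ and $\kappa\ne0$ at an interior point, Theorem \ref{main} gives the second. Both conditions are open. If the first fails, adding small bilinear terms makes $J>0$ at some interior point $b$. Adding a small multiple of $(x_1-b_1)(x_2-b_2)^2$ then makes $\kappa(b)\neq0$.
\end{proof}

\section{A cubic model}

Let $\Pi$ be the plane $t_1+t_2+t_3=0$, let $H$ be the hexagon $Q\cap\Pi$, and let
\[
V(t)=(t_1-t_2)(t_2-t_3)(t_3-t_1).
\]
Write $f_a(t)=f_a^{\bar p}(t)=(2d^a+t)/3$. Let $E_0\subset H$ be the gasket with all $p^w=\bar p$, and $\gamma_0$ its measure. We construct a dual solution showing that $\gamma_0$ is the unique maximizer of $\int V\,d\gamma$ among measures on $H$ with uniform marginals.

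Define an even function $\varphi$ on $[-1,1]$ by requiring, for $|s|\le1$,
\begin{equation}\label{phi}
\begin{aligned}
27\,\varphi\big(\tfrac s3\big)&=\varphi(s)-12s^2+\tfrac{28}3,\\
27\,\varphi\big(\tfrac{2+s}3\big)&=\varphi(s)+6s^2+12s+\tfrac{10}3 .
\end{aligned}
\end{equation}
Both equations give $27\varphi(\frac13)=\varphi(1)-\frac83$. They therefore define a contraction on even continuous functions. It preserves the $3$-Lipschitz functions, so $\varphi$ exists and is $3$-Lipschitz. Almost everywhere,
\begin{equation}\label{dphi}
9\,\varphi'\big(\tfrac s3\big)=\varphi'(s)-24s,\qquad 9\,\varphi'\big(\tfrac{2+s}3\big)=\varphi'(s)+12s+12 .
\end{equation}
By induction, the oscillation of $\varphi'$ on an interval of generation $j$ is $O(3^{-j})$. Hence $\varphi'$ is continuous off the cuts and has one-sided limits at them. From \eqref{dphi} we get $\varphi'(1-)=3$, $\varphi'(\frac13-)=-\frac73$ and $\varphi'(\frac13+)=-\frac13$. Since $\varphi$ is even,
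\begin{equation}\label{jump}
\varphi'(s+)-\varphi'(s-)=2\qquad\text{for }s=\pm\tfrac13 .
\end{equation}

\begin{lemma}\label{model}
The function $\psi_0(t)=\varphi(t_1)+\varphi(t_2)+\varphi(t_3)-V(t)$ is nonnegative on $H$ and vanishes exactly on $E_0$.
\end{lemma}

\begin{proof}
For $t\in\Pi$, expansion gives
\[
V(2d^2+t)=V(t)+16+12(t_3-t_1)+6t_1^2-12t_2^2+6t_3^2 .
\]
With \eqref{phi} and cyclic symmetry, this yields
\begin{equation}\label{self}
27\,\psi_0(f_a(t))=\psi_0(t),\qquad t\in H .
\end{equation}
Iterating, we see that $\psi_0=0$ on $E_0$. Let $\beta\le0$ be the minimum of $\psi_0$ on $H$. We claim that every minimizer $t$ lies in some $f_a(H)$.

Comparing $t$ with $-t$ shows that $V(t)\ge0$. Cyclic permutations and the map $t\mapsto-(t_2,t_1,t_3)$ preserve $\psi_0$ and $V$ and permute the $f_a(H)$. We may thus assume
\[
t=(x,y,-z),\qquad 0\le x\le y,\qquad z=x+y\le1 .
\]
If $x\le\frac13\le y$, then $t\in f_1(H)$. We exclude the other three cases.

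\emph{Case 1: $z\le\frac13$.} Here $3t\in H$, so $|3t|^2\le2$ and
\[
27\beta=\psi_0(3t)+28-12|3t|^2\ge\beta+4 .
\]
This contradicts $\beta\le0$.

In the remaining cases we fix $z$ and increase $w=y-x$. Since $V=\frac14w(9z^2-w^2)$, almost everywhere along this line
\[
2\,\frac{d\psi_0}{dw}=\varphi'(y)-\varphi'(x)-\tfrac12(9z^2-3w^2).
\]
Each case persists when $w$ increases slightly, so it suffices to show that this derivative is negative. By \eqref{dphi} and $|\varphi'|\le3$,
\begin{equation}\label{outer}
\varphi'(s')-\varphi'(s)\le\tfrac23+4(s'-s),\qquad \tfrac13<s\le s'<1 .
\end{equation}

\emph{Case 2: $x>\frac13$.} Then $z\ge\frac23+w$, so $\frac12(9z^2-3w^2)\ge2+6w$, and \eqref{outer} applies.

\emph{Case 3: $y<\frac13<z$.} Then $\frac12(9z^2-3w^2)\ge3z^2>\frac13$, while
\[
\varphi'(y)-\varphi'(x)=\tfrac19\big(\varphi'(3y)-\varphi'(3x)\big)-8w .
\]
If $x>\frac19$, this is at most $\frac2{27}$ by \eqref{outer}. If $x\le\frac19$, then $w=z-2x>\frac19$, and it is at most $\frac23-\frac89<0$.

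This proves the claim. Now \eqref{self} gives $27\beta\ge\beta$, so $\beta=0$. The zero set $Z$ satisfies $Z\subset\bigcup_af_a(Z)$, and hence $Z\subset E_0$.
\end{proof}

For $t\in E_0$, let $g_i(t)=\varphi'(t_i)$. If $t_i$ is a cut, the derivative is taken from the side onto which the small cubes containing $t$ project. Each $g_i$ is continuous on $E_0$. If $P$ is a smooth function with $P=-V$ on $\Pi$, then
\begin{equation}\label{foc}
g_i(t)+\partial_iP(t)\quad\text{is independent of $i$, for every }t\in E_0 .
\end{equation}
Indeed, at $\gamma_0$-almost every point this is the first order condition for a minimum of $\psi_0$, and it extends by continuity.

The next lemma will identify blow-up limits of potentials.

\begin{lemma}\label{rigid}
Let $W_i$ be Lipschitz functions on $[-1,1]$. Suppose that $\sum_iW_i(t_i)$ is constant on $E_0$ and that $W_1'(t_1)=W_2'(t_2)=W_3'(t_3)$ for $\gamma_0$-almost every $t$. Then the $W_i$ are affine with a common slope.
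\end{lemma}

\begin{proof}
Let $L(t)$ be the common derivative and $L_a$ its mean over $f_a(E_0)$. The measure $\sum_ap_a(f_a^p)_\#\gamma_0$ has uniform marginals for every $p\in\mathcal U$, so the integral of $\sum_iW_i(t_i)$ against it does not depend on $p$. Differentiate at $\bar p$ in a direction $q\in\Pi$, using dominated convergence. The variation of the weights contributes nothing, because the integrand is constant on $E_0$. What remains is
\[
\sum_a(q_{a+1}-q_{a-1})L_a=0 .
\]
The map $q\mapsto(q_{a+1}-q_{a-1})_a$ is $\sqrt3$ times a rotation of $\Pi$, so $L_1=L_2=L_3$. The same argument applies in every $Q_w$ after rescaling. Thus $L$ has the same mean on all the $Q_w$, and is constant almost everywhere.
\end{proof}

\section{Proof of the main theorem}

We first reduce Theorem \ref{main} to a normalized statement.

\begin{proposition}\label{normal}
Let $P$ be a homogeneous cubic with $P=-V$ on $\Pi$. There is $\delta>0$ such that the conclusions of Theorem \ref{main} hold whenever the marginals are uniform on the sides of a cube $Q_\emptyset$ with $r_\emptyset\le\delta$, and $c\in C^3(Q_\emptyset)$ satisfies
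\[
|c_{ij}-1|\le\delta\quad(i\neq j),\qquad |D^3c-D^3P|\le\delta .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, given Proposition \ref{normal}]
In the coordinates $y_i=\pm\int_{b_i}^{x_i}\rho_i$, the marginals are uniform on the sides of a cube. Consider first the unperturbed data. By \eqref{balance} and $J>0$, the signs can be chosen so that the three mixed second derivatives of the cost at $y=0$ are equal and positive. Replacing $c(y)$ by $A\,c(\lambda y)$, with $A>0$ and $\lambda\ne0$, we make them equal to $1$ and make $\kappa(0)=12$.

Let $P$ be the cubic part of the Taylor expansion at $0$. By \eqref{kappa},
\[
\kappa(0)=-\mathcal DP,\qquad \mathcal D=(\partial_1-\partial_2)(\partial_2-\partial_3)(\partial_3-\partial_1).
\]
The operator $\mathcal D$ is tangent to $\Pi$, annihilates each $t_i^3$, and has $\mathcal DV=12$. The cubic forms on $\Pi$ have the basis $t_1^3,t_2^3,t_3^3,V$. After subtracting multiples of the $y_i^3$ from the cost, we therefore have $P=-V$ on $\Pi$.

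Apply the same operations to the perturbed data. Derivatives of order at most three of the transformed cost depend continuously on those of $c$ and on the derivatives of order at most two of the $\rho_i$. So Proposition \ref{normal} applies if the $\delta$ of the theorem is small.
\end{proof}

The rest of this section proves the proposition. We take $\delta$ small, and $C$ denotes constants depending only on $P$.

The cost of a gasket plan is a continuous function of $(p^w)_w$ on a compact product of copies of $\mathcal U$. Let $\gamma$, with support $E$, minimize it. Let $\gamma_w$ be the normalized restriction of $\gamma$ to $Q_w$, pulled back to $Q$ by $F_w$. It has uniform marginals, and so has mean zero. Put $N_w=n(z_w)$. Then $|N_w-\one|\le C\delta$, and $|N_w-N_{w'}|\le Cr_w$ whenever $Q_{w'}\subset Q_w$. By \eqref{hess} and Taylor's theorem,
\begin{equation}\label{taylor}
r_w^{-3}c(F_w(t))=\frac{(N_w\cdot t)^2}{2r_w}+P_w(t)+(\text{functions of one variable}),
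\end{equation}
where $\|P_w-P\|_{C^1(Q)}\le C\delta$.

\begin{lemma}\label{flat}
For every $w$, we have $|p^w-\bar p|\le C\delta$, and $|N_w\cdot t|\le Cr_w$ on $\operatorname{spt}\gamma_w$.
\end{lemma}

\begin{proof}
Let $e_w$ be the maximum of $|N_w\cdot t|$ on $\operatorname{spt}\gamma_w$. By \eqref{flat0}, $e_w\le1/24$ for all $w$. Fix $w$, write $N=N_w$ and $r=r_w$, and put $e'=\max_ae_{wa}$.

Vary $p^w$ and keep all other parameters fixed. This replaces $\gamma_w$ by $\sum_ap_a(f^p_a)_\#\gamma_{wa}$. By \eqref{taylor}, $p^w$ minimizes over $\mathcal U$ the function
\[
\Phi(p)=\sum_ap_a\sigma_a(p)^2+\sum_ap_a^3\int(N\cdot t)^2d\gamma_{wa}+2r\sum_ap_a\int P_w\circ f^p_a\,d\gamma_{wa},
\]
where
\[
\sigma_a(p)=N\cdot m^a(p)=(1-p_a)(N_{a+1}-N_{a-1})+N_a(p_{a+1}-p_{a-1}).
\]
The affine map $\sigma$ vanishes at the probability vector
\[
p^*_a=1-\frac{2N_a}{N_1+N_2+N_3},
\]
which is within $C\delta$ of $\bar p$. For $N=\one$, its linear part multiplies lengths in $\Pi$ by $\sqrt3$. Hence $|p-p^*|\le|\sigma(p)|$.

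The integrals in the second sum of $\Phi$ are at most $e'^2+Cr$, and the third term is $Cr$-Lipschitz in $p$. Since $\frac14\le p_a\le\frac12$ on $\mathcal U$, the inequality $\Phi(p^w)\le\Phi(p^*)$ gives
\[
\tfrac14|\sigma(p^w)|^2\le\big(\tfrac32e'^2+Cr\big)\,|p^w-p^*| .
\]
Therefore
\begin{equation}\label{sig}
|p^w-p^*|\le|\sigma(p^w)|\le6e'^2+Cr .
\end{equation}
It follows that
\[
e_w\le|\sigma(p^w)|+\tfrac12(e'+Cr)\le\tfrac34e'+Cr .
\]
Iteration gives $e_w\le Cr_w$. The bound on $p^w$ then follows from \eqref{sig}.
\end{proof}

Let $u_i$ be a primitive of $s\mapsto c_i(X^i(s))$, and set
\[
\psi(x)=c(x)-u_1(x_1)-u_2(x_2)-u_3(x_3).
\]
This function is Lipschitz. At every point of $E$ none of whose coordinates is a cut, it is differentiable with zero gradient.

\begin{lemma}
$\psi$ is constant on $E$.
\end{lemma}

\begin{proof}
All gasket plans have the same marginals, so $p^w$ minimizes
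\[
p\mapsto\sum_ap_a\int\psi\circ F_w\circ f_a^p\,d\gamma_{wa}.
\]
By Lemma \ref{flat}, $p^w$ is interior to $\mathcal U$. Each integral has zero derivative at $p^w$, by dominated convergence. Hence the three integrals are equal there; that is, $\psi$ has the same $\gamma$-mean on the three children of $Q_w$. Its mean is then the same on every $Q_w$, and continuity finishes the proof.
\end{proof}

Normalize the $u_i$ so that $\psi=0$ on $E$. It remains to show that $\psi>0$ elsewhere. By \eqref{taylor}, we may write
\begin{equation}\label{resc}
r_w^{-3}\psi(F_w(t))=\frac{(N_w\cdot t)^2}{2r_w}+G_w(t),\qquad G_w(t)=P_w(t)+\sum_iU_{w,i}(t_i),
\end{equation}
with $U_{w,1}(0)=U_{w,2}(0)=0$.

Consider now a sequence of problems as in Proposition \ref{normal}, with $\delta_k\to0$, and a word $w_k$ for each. We use the index $k$ for the objects attached to $w_k$ in the $k$th problem.

\begin{lemma}\label{blow}
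Along a subsequence, $G_k$ converges uniformly on $Q$ to a function which equals $\psi_0$ on $H$. There is also $\lambda\in\R$ with the following property. Suppose that $s_k\to s$, where $s_k$ is not a cut on the $i$th axis for $\operatorname{spt}\gamma_k$.
\begin{enumerate}
\item If $s$ is not a cut of $E_0$, then $U_{k,i}'(s_k)\to\lambda+\varphi'(s)$.
\item If $s=\pm\frac13$ and $s_k$ lies to the right of the first generation cut near $s$, then $U'_{k,i}(s_k)\to\lambda+\varphi'(s+)$. If it lies to the left, the limit is $\lambda+\varphi'(s-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\operatorname{spt}\gamma_k$, put $Y_k(t)=N_k\cdot t/r_k$. The definition of the $u_i$ says that
\begin{equation}\label{grad}
U'_{k,i}(t_i)=-N_{k,i}Y_k(t)-\partial_iP_k(t)
\end{equation}
for $t\in\operatorname{spt}\gamma_k$, provided $t_i$ is not a cut. By Lemma \ref{flat}, $|Y_k|\le C$. Moreover, if $x,x'\in E\cap Q_{w'}$ and $Q_{w'}\subset Q_w$, the same lemma gives
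\[
|N_w\cdot(x-x')|\le|N_{w'}\cdot(x-x')|+Cr_wr_{w'}\le Cr_wr_{w'} .
\]
So $Y_k$ oscillates by at most $C2^{-j}$ on each cube of generation $j$.

Let $\tau_k:\Sigma\to\operatorname{spt}\gamma_k$ and $\tau:\Sigma\to E_0$ be the coding maps. By Lemma \ref{flat}, $\tau_k\to\tau$ uniformly. By the Arzel\`a--Ascoli theorem, we may assume $Y_k\circ\tau_k\to Y\circ\tau$ uniformly, with $Y$ continuous on $E_0$. The $U_{k,i}$ are uniformly Lipschitz by \eqref{grad}, and $G_k=-\frac12r_kY_k^2\to0$ on $\operatorname{spt}\gamma_k$. We may therefore also assume $U_{k,i}\to U_i$ uniformly, with
\[
P(t)+\sum_iU_i(t_i)=0\qquad\text{on }E_0 .
\]

Suppose $\omega_k\to\omega$ in $\Sigma$ and $s_k=\tau_k(\omega_k)_i$ is not a cut. Then \eqref{grad} gives
\begin{equation}\label{lim}
U_{k,i}'(s_k)\to-Y(t)-\partial_iP(t),\qquad t=\tau(\omega).
\end{equation}
Take $s_k=s$, where $s$ is not a cut for any of the gaskets involved. Every limit point of the corresponding $\omega_k$ codes the unique point of $E_0$ over $s$. By dominated convergence,
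\[
U_i'(t_i)=-Y(t)-\partial_iP(t)\qquad\text{for $\gamma_0$-almost every }t .
\]
In view of \eqref{foc}, the functions $W_i=U_i-\varphi$ satisfy the hypotheses of Lemma \ref{rigid}, with sum zero on $E_0$. Thus $U_i(s)=\varphi(s)+\lambda s+\beta_i$ with $\sum_i\beta_i=0$. This proves the assertion about $G_k$.

By continuity, $-Y-\partial_iP=\lambda+g_i$ on all of $E_0$. The remaining assertions follow from \eqref{lim} and the compactness of $\Sigma$. In the second, the side of the cut fixes the first letter of $\omega_k$, and hence that of $\omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{normal}]
We claim that for small $\delta$ every minimizer of $\psi$ on $Q_\emptyset$ belongs to $E$. Otherwise there are problems with $\delta_k\to0$ and minimizers $x^k\notin E$. Let $w_k$ be the longest word with $x^k\in Q_{w_k}$, and put $t^k=F_{w_k}^{-1}(x^k)$. Then $t^k$ lies in $Q$ but in none of the three rescaled children. Pass to a subsequence along which Lemma \ref{blow} holds and $t^k\to t^*$.

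Since $\psi(x^k)\le0$ and $r_k\to0$, \eqref{resc} shows that $t^*\in H$ and $\psi_0(t^*)\le0$. By Lemma \ref{model}, $t^*\in f_a(E_0)$ for some $a$. Some coordinate of $t^*$ is $\pm\frac13$, as otherwise $t^k$ would eventually lie in the $a$th child. The only points of $E_0$ on $\partial Q$ are $d^1,d^2,d^3$, so $t^*=f_a(d^{a'})$ with $a'\ne a$. Up to cyclic permutation,
\[
t^*=\big(\tfrac13,\tfrac13,-\tfrac23\big)\qquad\text{or}\qquad t^*=\big(-\tfrac13,\tfrac23,-\tfrac13\big).
\]

Let $j$ be the index with $|t^*_j|=\frac23$. This coordinate is not a cut of $E_0$. For $i\ne j$, let $\hat t^k_i$ be the point of the $i$th side of the $a$th child nearest to $t^k_i$. Choose $\hat t^k_j$ so that $v=t^k-\hat t^k$ is orthogonal to $N_k$. For large $k$ we have $\hat t^k\in Q$ and $v\neq0$. Also
\[
v\to0,\qquad \sum_iv_i=o(|v|),\qquad |v|\le C\sum_{i\ne j}|v_i| .
\]
For $i\ne j$, the segment from $\hat t^k_i$ to $t^k_i$ is either a point, or starts at a first generation cut and leads away from the child. Lemma \ref{blow} and \eqref{jump} therefore give
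\[
G_k(t^k)-G_k(\hat t^k)=\sum_i\big(\lambda+g_i(t^*)+\partial_iP(t^*)\big)v_i+2\sum_{i\ne j}|v_i|+o(|v|).
\]
By \eqref{foc}, the first sum is $o(|v|)$. The difference is thus positive for large $k$. The quadratic term in \eqref{resc} is the same at $t^k$ and $\hat t^k$, so this contradicts the minimality of $x^k$.

We conclude that $\psi\ge0$, with zero set $E$. Hence $\gamma$ is optimal and every optimal plan is carried by $E$. Lemma \ref{gasket} gives uniqueness. Finally, every cut is a first generation cut of some $Q_w$. If for $\delta_k\to0$ there were cuts at which $u_i'$ did not jump, Lemma \ref{blow} would contradict \eqref{jump}.
\end{proof}

\section{Examples}

\begin{example}\label{poly}
The cost $c^0=(x_1+x_2+x_3)^2+x_1^2x_2$ has $J(0)=8$ and $\kappa(0)=2$. Apply Theorem \ref{main} to small cubes centred at $0$, and rescale. For all small $\varepsilon\ne0$, the cost
\[
c=(x_1+x_2+x_3)^2+\varepsilon x_1^2x_2
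\]
with uniform marginals on $[-1,1]$ has a gasket plan as its only optimizer. The same is true of all nearby data.
\end{example}

\begin{example}
Let $c=-\sum_{i<j}|x_i-x_j|^p$ with $p>1$. At any triple of distinct points, $J>0$. If $s=x_1-x_2>0$, $t=x_2-x_3>0$ and $q=p-2$, then \eqref{kappa} gives
\[
\kappa=p(p-1)(p-2)\Big(\frac{t^q+(s+t)^q}{s}+\frac{s^q+(s+t)^q}{t}-\frac{s^q+t^q}{s+t}\Big).
\]
The last factor is positive. So Theorem \ref{main} applies at every triple of distinct points, for every exponent except the harmonic one, $p=2$.
\end{example}

\begin{example}
The costs $h(x_1+x_2+x_3)$ with $h''>0$, and $x_1x_2x_3$ on the positive octant, have $J>0$ and $\kappa\equiv0$. These are the costs with two-dimensional solutions studied in \cite{P1,DGN,GZ}.
\end{example}

\begin{example}
Let $m\ge3$ and $n\ge1$, let all marginals be uniform on $[-1,1]^n$, and take the polynomial cost
\[
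\sum_{\alpha=1}^nc(x_1^\alpha,x_2^\alpha,x_3^\alpha)+\sum_{j=4}^m|x_j-x_1|^2 ,
\]
with $c$ from Example \ref{poly}. All terms can be minimized simultaneously. This forces $x_j^\alpha=T_j(x_1^\alpha)$ for $j=2,3$ and $x_j=x_1$ for $j\ge4$. The optimal plan is therefore unique, and by Fubini's theorem its map is not Lipschitz on any set of positive measure. We make no stability claim for this example.
\end{example}

\section{The invariant $\kappa$}

The next two propositions show that $\kappa$ separates the costs that admit diffuse solutions from those that do not.

\begin{proposition}
Suppose that $c$ is $C^3$, with $J>0$ and $\kappa\equiv0$ near $b$. Then there is a surface $S$ through $b$ such that every probability measure on $S$ is optimal for its own marginals.
\end{proposition}

\begin{proof}
By the Frobenius theorem, there is an integral surface $S$ of $\theta=0$ through $b$. On $S$ we have $dx_i\ne0$ and, by \eqref{hess}, $dc_i=h_i\,dx_i$. So near $b$ there are $C^2$ functions $u_i$ with $u_i'(x_i)=c_i(x)$ and $u_i''(x_i)=h_i(x)$ on $S$. The function $\psi=c-\sum_i u_i$ has zero gradient on $S$ and is therefore constant there. Its Hessian on $S$ is $n\otimes n$, so it is convex in $x_1$ near $b$. As $S$ is a graph over $(x_2,x_3)$, the minimum of $\psi$ on a small box around $b$ is its value on $S$. Restrict $S$ to that box.
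\end{proof}

\begin{proposition}
Suppose that $c$ is $C^3$, with $J>0$ and $\kappa\neq0$ on a compact box. For absolutely continuous marginals on the sides of the box, every optimal plan is concentrated on a set which meets each plane $\{x_1=\text{const}\}$ in at most countably many points.
\end{proposition}

\begin{proof}
By duality \cite{K,GS}, there are $c$-conjugate, hence semiconcave, functions $u_i$ such that $\psi=c-\sum_i u_i$ is nonnegative and vanishes on the support of the plan. By Alexandrov's theorem, the plan is concentrated on the set $Z$ of interior zeros of $\psi$ at which all $u_i$ have second order expansions. At $x\in Z$ we have $u_i'(x_i)=c_i(x)$, and the matrix
\[
A=n\otimes n+\operatorname{diag}(\eta_i),\qquad \eta_i=h_i(x)-u_i''(x_i),
\]
is positive semidefinite. Its kernel contains every limiting direction of secants of $Z$ at $x$.

Each slice $Z\cap\{x_1=\text{const}\}$ has countably many isolated points. At a point which is not isolated in its slice, $Av=0$ for some $v\ne0$ with $v_1=0$. The first row gives $n\cdot v=0$, so $v_2v_3\ne0$. The other rows then give $\eta_2=\eta_3=0$.

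Consider those points of this kind at which $\eta_1\neq0$. There the kernel is $\R v$, so $|x'-x|=O(|x_2'-x_2|)$ and $|x_1'-x_1|=o(|x_2'-x_2|)$ as $x'\to x$ in $Z$. These points split into countably many sets on which $x_1$ is a Lipschitz function of $x_2$ with zero derivative. Their projection on the first axis is null, and they may be discarded.

The remaining points satisfy $(c_1(x),h_1(x))=(u_1'(x_1),u_1''(x_1))$. Differentiating $dc_1=n_1\theta+h_1dx_1$ and wedging with $\theta$ gives $\theta\wedge dh_1\wedge dx_1=-n_1\,\theta\wedge d\theta$. Hence
\[
dx_1\wedge dc_1\wedge dh_1=-n_1^2\,\kappa\;dx_1\wedge dx_2\wedge dx_3\neq0 .
\]
So $(x_1,c_1,h_1)$ is locally injective, and these points are countable in each slice.
\end{proof}

Other conditions for concentration on countably many graphs are given in \cite{MP}. Theorem \ref{main} shows that here the graphs cannot be taken to be Lipschitz.

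\section{Application to the Coulomb cost}

Let $d\ge2$. We consider three identical marginals on $\R^d$ and the cost
\[
\mathcal C(x_1,x_2,x_3)=\sum_{i<j}\frac1{|x_i-x_j|}.
\]
For radial marginals the problem reduces to one dimension \cite{P2}, with cost
\[
c(r_1,r_2,r_3)=\min\{\mathcal C(x_1,x_2,x_3):|x_i|=r_i\}.
\]
Seidl, Gori-Giorgi and Savin \cite{SGS} proposed piecewise monotone maps between the radii. These are not always optimal \cite{CS}, and on a thin shell fractal trial maps have lower energy \cite{S}. We show that fractal maps can be the exact solution.

\begin{theorem}\label{coulomb}
There are radii $0<b_1<b_2<b_3$ such that $c$ is analytic near $b$, with $J(b)>0$ and $\kappa(b)\ne0$, and such that the following holds. Let $\mu_1,\mu_2,\mu_3$ be as in Theorem \ref{main}, with $\delta$ small enough, and let $\rho$ be the radial measure on $\R^d$ under which $|x|$ has law $\frac13(\mu_1+\mu_2+\mu_3)$. Then, under every optimal plan for $\mathcal C$ with marginals $\rho$, the three radii in increasing order are distributed according to one and the same gasket plan.
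\end{theorem}

Thus the fractal structure is stable among radial densities with one electron in each of three thin shells. The main point is to show that $\kappa$ does not vanish identically. The second order expansion of $c$ at $\one$ is known \cite{CS,S}; we rederive it along the way.

\begin{lemma}\label{red}
Near $\one$, the function $c$ is analytic and $\kappa\not\equiv0$. Moreover $c_{ij}(\one)=\sqrt3/5$ for $i\ne j$.
\end{lemma}

\begin{proof}
Put $\ell_1=|x_2-x_3|$ and
\[
M=\sum_i\ell_i^3,\qquad R_1=(\ell_2+\ell_3)(\ell_2^3+\ell_3^3)-\ell_1^2\ell_2\ell_3,\qquad K_1=R_1M^{-4/3},
\]
and define the other $\ell_i,R_i,K_i$ cyclically. For $r=\one$ we have $\sum_i\ell_i^2\le9$, so by convexity the minimizers are the equilateral triangles of side $\sqrt3$. For $r$ near $\one$, all minimizers are close to such triangles.

The force on the first particle is
\[
-\nabla_{x_1}\mathcal C=\frac M{\ell_2^3\ell_3^3}(x_1-x_*),\qquad x_*=\frac1M\sum_i\ell_i^3x_i .
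\]
At a minimizer all three forces are radial. The three lines joining $x_*$ to the $x_i$ then contain the origin, so $x_*=0$. Computing $|x_1-x_*|$ from the side lengths gives
\begin{equation}\label{radii}
r_1=\ell_2\ell_3\sqrt{R_1}/M,\qquad\text{and cyclically.}
\end{equation}
At an equilateral triangle, vary $\log\ell_i$ at rates $\xi_i$ with $\sum_i\xi_i=0$. Then $\log M$, $\log R_i$ and $\log r_i$ vary at rates $0$, $-3\xi_i$ and $-\frac52\xi_i$. Together with homogeneity, this shows that \eqref{radii} is a local analytic diffeomorphism. Hence $c=\sum_i1/\ell_i$ is analytic in $r$. Since the forces are radial,
\begin{equation}\label{force}
c_i=-|\nabla_{x_i}\mathcal C|=-K_i^{3/2}\,r_i^{-2}.
\end{equation}
Thus $c_i(\one)=-1/\sqrt3$, and in the variation above $\log|c_i|$ changes at rate $\frac12\xi_i$. So $D^2c(\one)$ has eigenvalue $1/(5\sqrt3)$ on $\Pi$. By homogeneity it has eigenvalue $2/\sqrt3$ on $\one$. This gives $c_{ij}(\one)=\sqrt3/5$.

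Suppose that $\kappa\equiv0$ near $\one$. Let $X=\sum_ir_i\partial_{r_i}$ and $\vartheta=\theta/\theta(X)$. The form $\vartheta$ is invariant under dilations and $\vartheta(X)=1$, so $\iota_Xd\vartheta=0$. Contracting $\vartheta\wedge d\vartheta=0$ with $X$ gives $d\vartheta=0$. By \eqref{hess} and \eqref{force}, $dr_i$ and $dK_i$ are independent and $\vartheta$ lies in their span. Since $dK_i(X)=0$, there are functions $\nu_i$ with
\[
\vartheta=d\log r_i+\nu_i\,dK_i,\qquad d\nu_i\wedge dK_i=0 .
\]
Subtract these identities for $i=1,2$, and use $r_1/r_2=(\ell_2/\ell_1)\sqrt{K_1/K_2}$. Restrict the result to the connected analytic surface
\[
S=\{\ell\in\R^3:\ M=9\sqrt3,\ \ell_2>0,\ \ell_3>0\}.
\]
Near the equilateral point of $S$ we obtain
\[
d\log(\ell_1/\ell_2)=\alpha\,dR_1+\beta\,dR_2,\qquad d\alpha\wedge dR_1=0 .
\]

Now take a point of $S$ with $\ell_1=0$ and $\ell_2\ne\ell_3$. There, in the coordinates $(\ell_1,\ell_3)$,
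\[
dR_1=M\big(1-\ell_3^2/\ell_2^2\big)\,d\ell_3,\qquad dR_2=\ell_3(\ell_3^2-\ell_2^2)\,d\ell_1+4\ell_3^3\,d\ell_3 .
\]
In particular $dR_1\wedge dR_2\neq0$ at this point. The formula
\[
\alpha=\frac{d\log(\ell_1/\ell_2)\wedge dR_2}{dR_1\wedge dR_2}
\]
extends $\alpha$ to a quotient of analytic functions on $S$. By analytic continuation, $d\alpha\wedge dR_1=0$ wherever this quotient is defined. Near the chosen point, $|\alpha|\to\infty$ as $\ell_1\to0$, because $d\ell_1\wedge dR_2\neq0$. But $\alpha$ is locally constant along the level curves of $R_1$, which cross $\{\ell_1=0\}$ transversally. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coulomb}]
By Lemma \ref{red}, there is a quadratic polynomial $q$ with
\[
c(\one+y)=\sum_iq(y_i)+\tfrac{\sqrt3}{10}(y_1+y_2+y_3)^2+O(|y|^3).
\]
Take $b=\one+\varepsilon(-3,1,2)$ with $\varepsilon>0$ small. Three numbers drawn from $\{-3,1,2\}$ sum to zero only if they are distinct. Hence there are constants $\pi_i=q(b_i-1)+O(\varepsilon^3)$ such that
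\[
c(b_i,b_j,b_k)\ge\pi_i+\pi_j+\pi_k ,
\]
with equality exactly when $i,j,k$ are distinct. This property persists when $b$ is moved slightly and a common constant is added to the $\pi_i$. Since $\kappa$ is analytic and not identically zero, we may assume $\kappa(b)\neq0$.

Theorem \ref{main} provides a gasket plan $\gamma$, with support $E$, and potentials $u_i$. Their derivatives are values of $c_i$, so their Lipschitz constants are bounded independently of $\delta$. We can therefore normalize them so that $u_i=\pi_i+O(\delta)$. Define $u=u_i$ on $I_i$. For small $\delta$ and all $r\in(I_1\cup I_2\cup I_3)^3$,
\[
c(r)\ge u(r_1)+u(r_2)+u(r_3),
\]
with equality exactly when the increasing rearrangement of $r$ lies in $E$. Consequently $\mathcal C(x)\ge\sum_iu(|x_i|)$ on $(\operatorname{spt}\rho)^3$.

Draw $r$ from $\gamma$, take a minimizing triangle with these radii, and apply a uniformly random orthogonal map and a uniformly random relabelling. The resulting plan has marginals $\rho$ and attains equality. So every optimal plan attains equality almost everywhere. Its ordered radii then lie in $E$ and have marginals $\mu_1,\mu_2,\mu_3$. By Lemma \ref{gasket}, their law is $\gamma$.
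\end{proof}

\end{document}
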